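\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Rmk*}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\Li}{\mathcal{L}}

\begin{document}
\title[Closed orbits of reversible Reeb flows]{Equivariant Floer homology and closed orbits of reversible Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

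\begin{abstract}
We prove existence of infinitely many closed orbits for Reeb flows with a free reversing symmetry on boundaries of certain Liouville domains. No convexity or nondegeneracy is assumed. Examples are all star-shaped hypersurfaces in $\C^{2m}$ with quaternionic symmetry and all reversible Reeb flows on the unit cotangent bundle of $\CP^{2m}$. For complex conjugation we show that a nondegenerate real dynamically convex hypersurface in $\C^3$ has three or infinitely many brake orbits.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Let $(W,\lambda)$ be a Liouville domain of dimension $2n\geq4$ with boundary $Y$ and contact form $\alpha=\lambda|_Y$. We assume throughout that $c_1(W)=0$ and $\Ho^1(Y;\Z)=0$.

\begin{Def}
A \emph{reversor} is a diffeomorphism $\rho:Y\to Y$ with $\rho^*\alpha=-\alpha$. It is called \emph{free} if no odd power of $\rho$ has a fixed point.
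\end{Def}

A reversor conjugates the Reeb flow to its inverse. The model is the map $(q,p)\mapsto(q,-p)$ on the unit cotangent bundle of a Riemannian manifold, which is free.

Two problems form the background of this article. The first is the $n$-or-$\infty$ conjecture, which goes back to Ekeland \cite{Ek}. It predicts that a star-shaped hypersurface in $\C^n$ has at least $n$ simple closed Reeb orbits, and infinitely many if it has more than $n$. \c{C}ineli-Ginzburg-G\"urel \cite{CGG1} proved the lower bound under dynamical convexity. For nondegenerate dynamically convex flows they proved the second part in the centrally symmetric case \cite{CGG1} and for $n=3$ \cite{CGG2}. For $n\geq3$ and without further assumptions even a second orbit is not known to exist, see \cite{CGG2}.

The second is the closed geodesic problem. Infinitely many closed geodesics were found on Riemannian two-spheres by Bangert \cite{Ba} and Franks \cite{Fr}, and recently on all spheres \cite{OAI}, on projective spaces \cite{CDZ}, and on all closed manifolds with finite fundamental group \cite{CG1,CG2}. It is natural to ask whether this is a property of geodesic flows, or of all Reeb flows with a free reversor. Our first result answers this question for a class of contact manifolds.\\[1ex]
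\noindent\textbf{Theorem A.}
\emph{Assume that the Euler characteristic $\chi(W)$ is odd and that the symplectic cohomology $\SH^*(W;\Z[\frac12])$ vanishes. If $\alpha$ has a free reversor, then its Reeb flow has infinitely many simple closed orbits.}\\[1ex]
We denote by $j(z_1,z_2,\ldots,z_{2m-1},z_{2m})=(-\bar z_2,\bar z_1,\ldots,-\bar z_{2m},\bar z_{2m-1})$ the quaternionic structure of $\C^{2m}$.

\begin{Cor}\label{cor:quaternionic}
Every smooth $j$-invariant star-shaped hypersurface in $\C^{2m}$ carries infinitely many simple closed Reeb orbits. In particular, it satisfies the $n$-or-$\infty$ conjecture.
\end{Cor}

\begin{Cor}\label{cor:cotangent}
Let $M$ be a closed simply connected manifold which is not spin and has odd Euler characteristic, for instance $M=\CP^{2m}$. Then every smooth fiber-wise star-shaped hypersurface in $T^*M$ which is invariant under $(q,p)\mapsto(q,-p)$ carries infinitely many simple closed Reeb orbits.
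\end{Cor}

\begin{Rmk*}$ $
\begin{itemize}
\item Nothing is assumed about indices or nondegeneracy. The reversor need not have finite order and need not extend to $W$.
\item The hypothesis on the reversor cannot be dropped. An irrational ellipsoid has $n$ simple closed orbits, and complex conjugation is a reversor of it which is not free.
\item For unit cotangent bundles of Riemannian metrics Corollary \ref{cor:cotangent} is contained in \cite{CDZ,CG1,CG2}. The point here is that the fibers need not be convex, so that there is no energy functional on the loop space of $M$. We do not use these papers.
\item The geodesic flow of a Riemannian two-sphere lifts to a Reeb flow with a free reversor on the standard contact $S^3$. Thus, Theorem A contains the theorem of Bangert and Franks.
\end{itemize}
\end{Rmk*}

We now turn to the basic reversor with fixed points. Let $Y\subset\C^n$ be star-shaped and invariant under complex conjugation. A closed Reeb orbit meeting the Legendrian sphere $\Lambda=Y\cap\R^n$ is called a \emph{brake orbit}. We denote by $\mathcal{B}(Y)$ the set of simple brake orbits. We call $Y$ \emph{nondegenerate} if all Reeb chords of $\Lambda$ are nondegenerate. The notion of \emph{real dynamical convexity} is recalled in Section \ref{sec:brake}. It holds for all strictly convex $Y$, see \cite{KKK}.

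For $n=2$ Frauenfelder-Kang \cite{FK} proved that dynamically convex $Y$ have two or infinitely many brake orbits. Gao-Li \cite{GL} proved $\#\mathcal{B}(Y)\geq n$ for nondegenerate real dynamically convex $Y$. They obtained $\#\mathcal{B}(Y)\in\{n,\infty\}$ under the additional hypothesis that no brake orbit has a negative real Floquet multiplier. We remove this hypothesis for $n=3$.\\[1ex]
\noindent\textbf{Theorem B.}
\emph{Let $Y\subset\C^n$ be nondegenerate and real dynamically convex, and assume that $\mathcal{B}(Y)$ is finite. Then $\#\mathcal{B}(Y)\leq2n-1$. If $n=3$ then $\#\mathcal{B}(Y)=3$.}

\begin{Rmk*}
Our results fall short of the general problems. Theorem A says nothing about hypersurfaces without symmetry, nor about the unit cotangent bundles of $S^k$ and $\CP^{k}$ with $k\geq3$, except $\CP^{2m}$. Theorem B does not give the exact count for $n\geq4$. Section \ref{sec:example} shows why its proof stops there.
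\end{Rmk*}

The proof of Theorem A starts with an idea of \cite{CGG1}, which builds on Shelukhin \cite{Sh}. If there are finitely many orbits, the dimension of filtered symplectic cohomology is bounded. By the Smith inequality of Seidel \cite{Se} and Shelukhin-Zhao \cite{SZ} it is then maximal on long intervals of periods. In \cite{CGG1} dynamical convexity is used to compute the maximum. We do not compute it. Instead we use that the Smith inequality is an equality on these intervals. This makes the continuation maps in $\Z/p$-equivariant Floer cohomology injective, so that no orbit cancels another. As in the Morse theory of closed geodesics, the reversor arranges the orbits in pairs. Hence each Betti number keeps its parity along the interval. One of them is odd, and this contradicts the vanishing of symplectic cohomology.

Theorem B is obtained by comparing two formulas for the index of a chord, one in terms of actions and one in terms of Floquet multipliers. This is the strategy of \cite{CGG2} for closed orbits. We apply it to the wrapped Floer homology computed in \cite{GL}.

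\subsubsection*{Organization of the article}
In Section \ref{sec:floer} we collect the properties of Floer cohomology which we need. Theorem A and its corollaries are proved in Section \ref{sec:free}. Theorem B is proved in Section \ref{sec:brake} as Corollary \ref{cor:bound} and Proposition \ref{prop:three}. Section \ref{sec:example} contains a numerical example. In Appendix \ref{app} we prove a lemma on sums of integer parts.

\section{Floer cohomology for Liouville domains}\label{sec:floer}

\noindent In this section and the next we assume that the Reeb flow has only finitely many simple closed orbits, with periods $a_1,\ldots,a_r$. Then all closed orbits are isolated and the spectrum $\Sp=\bigcup_ia_i\N$ is discrete. A number $t>0$ is called \emph{regular} if $t\notin\Sp$. If $t$ is regular, so is $t/k$ for all $k\in\N$. Coefficients are in $\F_p$ for an odd prime $p$. We grade by a trivialization of $\det_\C TW$. Its restriction to $Y$ is unique up to homotopy, since $\Ho^1(Y;\Z)=0$.

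\subsection{The non-equivariant case}

We fix a large regular $T$ and a Hamiltonian function $H$ on the completion of $W$. It vanishes on $W$, is a convex function of the radial coordinate on the cylindrical end, is strictly convex where its slope lies in $(0,T)$, and has slope $T$ at infinity. Its nonconstant 1-periodic orbits form one circle for each closed Reeb orbit of period less than $T$. Their action is a strictly monotone function of this period.

We pass to a small nondegenerate perturbation of $H$. For regular $t<T$ the generators coming from $W$ and from Reeb orbits of period less than $t$ span a subcomplex $C(t)$ of the Floer cochain complex. For regular $s<t$ we set
\[
V^*(t):=\Ho^*\big(C(t)\big),\qquad E^*(s,t):=\Ho^*\big(C(t)/C(s)\big).
\]
These groups and the exact sequence
\begin{equation}\label{eqn:les}
\cdots\to V^*(s)\to V^*(t)\to E^*(s,t)\to V^{*+1}(s)\to\cdots
\end{equation}
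do not depend on $T$. The group $V^*(t)$ is the Floer cohomology of any admissible Hamiltonian function of slope $t$. It equals $\Ho^*(W)$ for small $t$, and its direct limit is $\SH^*(W)$. If $(s,t)$ contains exactly one point $a\in\Sp$, then $E^*(s,t)$ is the direct sum of the local Floer cohomologies $\HF^*_{\mathrm{loc}}(y)$ of the closed Reeb orbits $y$ of period $a$. We refer to \cite{CGG1,GS,McL} for these facts.

The following proposition is well-known for a fixed field, see \cite{CGG1,GS}. We need that the constants do not depend on $p$.

\begin{Prop}\label{prop:bounds}
Assume $\SH^*(W;\Z[\frac12])=0$. Then there are constants $B,C>0$ such that for all odd primes $p$ the following holds.
\begin{enumerate}
\item The map $V^*(s)\to V^*(t)$ vanishes if $t>s+C$.
\item $\dim V(t)\leq B$ for all regular $t$.
\end{enumerate}
\end{Prop}

\begin{proof}
Over $\Z[\frac12]$ the unit vanishes in the direct limit, and hence at some regular slope $C$. Then it vanishes in $V^0(C)$ for every odd $p$. For $t>s+C$ the map $V^*(s)\to V^*(t)$ is the pair-of-pants product with this class. This proves (1).

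We choose a regular $t'\in(t+C,t+C+1)$. By (1) and \eqref{eqn:les} we have $\dim V(t)\leq\dim E(t,t')$. At most $\sum_i\big(1+(C+1)/a_i\big)$ closed orbits have their period in $(t,t')$. Thus, it suffices to bound $\dim\HF_{\mathrm{loc}}(x^k)$ for a simple orbit $x$, independently of $k$ and $p$.

Let $P$ be the local return map of $x$. Then $\dim\HF_{\mathrm{loc}}(x^k)\leq2\dim\HF_{\mathrm{loc}}(P^k)$, see \cite{McL,CGG1}. Let $d$ be the least common multiple of the orders of those Floquet multipliers which are $k$-th roots of unity. By the persistence theorem of Ginzburg-G\"urel \cite[Theorem 1.1]{GG} the groups $\HF_{\mathrm{loc}}(P^k)$ and $\HF_{\mathrm{loc}}(P^d)$ have the same dimension. Only finitely many values of $d$ occur. For each of them the dimension is bounded, over every field, by the number of fixed points of one nondegenerate perturbation of $P^d$.
\end{proof}

\subsection{The equivariant case}

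The time-1-map of $H$ is the $p$-th iterate of the time-1-map $\phi$ of $\frac1pH$. We choose the perturbation $\frac1p$-periodic in time, so that this remains true. Shelukhin-Zhao \cite{SZ} construct the $\Z/p$-equivariant Floer complex of $\phi^p$ together with its action filtration. It provides complexes
\[
K(t)=C(t)\otimes\F_p[u]\otimes\Lambda[\theta],\qquad\deg u=2,\quad\deg\theta=1,
\]
such that $K(s)$ is a subcomplex of $K(t)$ for $s<t$. The differential is $\F_p[u]$-linear of degree one. It preserves the decreasing filtration by the degree in $u$ and $\theta$, and the graded pieces of this filtration are copies of the Floer complex $C(t)$. We set
\[
V_p^*(t):=\Ho^*\big(K(t)\big),\qquad E_p^*(s,t):=\Ho^*\big(K(t)/K(s)\big).
\]
These are finitely generated graded $\F_p[u]$-modules, related by an exact sequence as in \eqref{eqn:les}. Setting $u=\theta=0$ defines a map $\pi_t:V_p^*(t)\to V^*(t)$ which commutes with the maps induced by $s<t$.

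The main theorem of \cite{SZ} states that in every action window the equivariant pair-of-pants product becomes an isomorphism after inverting $u$. It identifies the localized equivariant cohomology of $\phi^p$ in the window $pI$ with the Floer cohomology of $\phi$ in the window $I$, tensored with $\F_p((u))\otimes\Lambda[\theta]$. Since $\frac1pH$ has slope $T/p$, this reads as follows.

\begin{Thm}[\cite{SZ}]\label{thm:SZ}
For regular $s<t$ the ranks over $\F_p[u]$ are
\[
\operatorname{rank}V_p(t)=2\dim V(t/p),\qquad\operatorname{rank}E_p(s,t)=2\dim E(s/p,t/p).
\]
\end{Thm}

For $k\in\Z$ we abbreviate
\[
h_t(k):=\sum_{i\leq k}\dim V^i(t).
\]

\begin{Lemma}\label{lemma:formal}
For regular $t$ we have the Smith inequality $\dim V(t)\geq\dim V(t/p)$. If equality holds, then $V_p(t)$ is a free $\F_p[u]$-module and in each degree $k$
\[
\dim V_p^k(t)=h_t(k),\qquad\dim\ker\big(\pi_t|_{V_p^k(t)}\big)=h_t(k-1).
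\]
\end{Lemma}

\begin{proof}
The filtration of $K(t)$ gives a spectral sequence of $\F_p[u]$-modules converging to $V_p(t)$. Its first page is $V(t)\otimes\F_p[u]\otimes\Lambda[\theta]$, which is free of rank $2\dim V(t)$. Together with Theorem \ref{thm:SZ} this gives the inequality.

A nonzero differential on a free module lowers the rank. Hence, in case of equality all differentials vanish. Then $V_p(t)$ is free and the edge homomorphism $\pi_t$ is surjective. The formulas follow, since $\F_p[u]\otimes\Lambda[\theta]$ is one-dimensional in each nonnegative degree.
\end{proof}

\section{Free reversors}\label{sec:free}

\subsection{Orbits come in pairs}

\begin{Lemma}\label{lemma:even}
Assume that $\alpha$ has a free reversor $\rho$ and that $(s,t)$ contains exactly one point $a\in\Sp$. Then $E^k(s,t)$ and $E_p^k(s,t)$ have even dimension for all $k$.
\end{Lemma}

\begin{proof}
For a closed Reeb orbit $y$ we set $\bar y(\tau):=\rho(y(-\tau))$. This is a closed Reeb orbit of the same period. Thus, $y\mapsto\bar y$ permutes the finitely many orbits of period $a$, taken up to time shift. Suppose that this permutation has a cycle of odd length $m$. Then $\rho^m$ maps the image of an orbit to itself and reverses its orientation. Hence $\rho^m$ has a fixed point, which is excluded. Therefore all cycles have even length.

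We choose disjoint isolating neighborhoods of the corresponding circles of 1-periodic orbits of $H$ in the loop space, each invariant under rotation of loops. For a sufficiently small perturbation all trajectories counted in $K(t)/K(s)$ have small energy, and so each of them stays in one of these neighborhoods. This is the usual localization argument, see \cite{SZ,McL}. It gives
\[
E_p^*(s,t)=\bigoplus_y\HF^*_{\mathrm{loc},\Z/p}(y).
\]
The summands only involve data near $y$ in the symplectization and are independent of the choice of these data. It remains to show that the summands of $y$ and $\bar y$ have the same dimension in each degree.

We extend $\rho$ to the symplectization by $(r,x)\mapsto(r,\rho(x))$. This map is anti-symplectic and preserves $H$. It transforms Floer data $(H_\tau,J_\tau)$ near $y$ into Floer data $(H_{-\tau}\circ\rho^{-1},-\rho_*J_{-\tau})$ near $\bar y$. The map
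\[
v(\sigma,\tau)\longmapsto\rho\big(v(\sigma,-\tau)\big)
\]
identifies the solutions of the two Floer equations. It also identifies the solutions of the parametrized equations which define the equivariant differential, if we replace the generator of $\Z/p$ by its inverse. This replacement is an automorphism of the group and does not change dimensions.

Finally, we compare gradings and signs. Applying $d\rho$ and complex conjugation to a trivialization of the tangent bundle along a loop gives a trivialization along the image loop. If the first is compatible with the trivialization of the determinant line, so is the second, because the latter trivialization is unique up to homotopy on $Y$. In these trivializations the Cauchy-Riemann operators defining degree and orientation line of corresponding generators are complex conjugate. Thus, degrees agree and the orientation lines are identified compatibly with gluing. This proves the claim for $E_p$. The same argument applies to $E$.
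\end{proof}

\begin{Cor}\label{cor:odd}
If $\alpha$ has a free reversor, then $\dim V(t)\equiv\chi(W)\bmod2$ for all regular $t$.
\end{Cor}

\begin{proof}
This holds for small $t$, where $V^*(t)=\Ho^*(W)$. By \eqref{eqn:les} and Lemma \ref{lemma:even} the parity does not change when $t$ crosses a point of $\Sp$.
\end{proof}

\subsection{Long intervals without cancellation}

The next proposition does not use a reversor.

\begin{Prop}\label{prop:interval}
Assume $\SH^*(W;\Z[\frac12])=0$ and let $L>0$. Then there exist an odd prime $p$, an integer $D\leq B$, and an open interval $J$ of length greater than $L$ such that for all regular $s<t$ in $J$
\begin{enumerate}
\item $\dim V(t)=\dim V(t/p)=D$,
\item the map $V_p^*(s)\to V_p^*(t)$ is injective.
\end{enumerate}
\end{Prop}

\begin{proof}
We set $N:=\sum_i(1+1/a_i)$ and choose an odd prime $p>(N+1)L$. By Proposition \ref{prop:bounds} the function $\dim V(t)$ has a maximum $D\leq B$. It is attained on an open interval $I$ disjoint from $\Sp$. By the Smith inequality $\dim V(t)=D$ for all regular $t\in p^mI$ and all $m\geq0$.

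We choose $m$ such that $p^mI$ has length greater than one. An interval of length one contains at most $N$ points of $\Sp$. Hence $p^mI$ contains an open interval $J_0$ of length $1/(N+1)$ which is disjoint from $\Sp$. We set $J:=pJ_0$. Then $J$ has length greater than $L$ and (1) holds.

For regular $s<t$ in $J$ we have $E(s/p,t/p)=0$. By Theorem \ref{thm:SZ} the module $E_p(s,t)$ is torsion, and therefore so is the kernel of $V_p(s)\to V_p(t)$. On the other hand $V_p(s)$ is free by (1) and Lemma \ref{lemma:formal}. Thus, the kernel vanishes.
\end{proof}

\subsection{Proof of Theorem A}

We argue by contradiction and assume that there are finitely many simple closed orbits. We apply Proposition \ref{prop:interval} with $L=(B+1)(C+1)$. Below, all numbers $s,t$ are regular and lie in $J$, so that Lemma \ref{lemma:formal} applies to them.\\[1ex]
\underline{Step 1}:\quad The parity of $h_t(k)$ does not depend on $t$.\\[1ex]
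We may assume that $(s,t)$ contains exactly one point of $\Sp$. By injectivity the exact sequence breaks up into short exact sequences
\[
0\to V_p^k(s)\to V_p^k(t)\to E_p^k(s,t)\to0.
\]
Thus, $h_t(k)-h_s(k)=\dim E_p^k(s,t)$, which is even by Lemma \ref{lemma:even}.\\[1ex]
\underline{Step 2}:\quad If $t>s+C$ then $h_s(k)\leq h_t(k-1)$ for all $k$.\\[1ex]
The map $V^k(s)\to V^k(t)$ vanishes by Proposition \ref{prop:bounds}. Therefore, the injective map $V_p^k(s)\to V_p^k(t)$ takes values in $\ker\pi_t$. The claim follows from the dimension formulas in Lemma \ref{lemma:formal}.\\[1ex]
\underline{Step 3}:\quad Conclusion.\\[1ex]
We have $h_t(k)=0$ for very negative $k$ and $h_t(k)=D$ for large $k$. The number $D$ is odd by Corollary \ref{cor:odd}. Let $k_0$ be the least $k$ for which $h_t(k)$ is odd. By Step 1 it does not depend on $t$. Since $h_t(k_0-1)$ is even, $h_t(k_0-1)<h_t(k_0)$. With Step 2 we obtain
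\[
h_s(k_0)\leq h_t(k_0-1)<h_t(k_0)\qquad\text{whenever }t>s+C.
\]
The interval $J$ contains regular numbers $t_0<\ldots<t_D$ with $t_{i+1}>t_i+C$. Since $h_{t_0}(k_0)\geq1$ we conclude $h_{t_D}(k_0)\geq D+1$. This contradicts $h_{t_D}(k_0)\leq\dim V(t_D)=D$.\qed

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor:quaternionic}]
A star-shaped domain has Euler characteristic one and vanishing symplectic cohomology. The map $j$ reverses the radial Liouville form. Its odd powers are $\pm j$, and these have no nonzero fixed vector because $j^2=-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cotangent}]
Let $W\subset T^*M$ be the domain bounded by the hypersurface. Then $c_1(W)=0$ and $\chi(W)=\chi(M)$ is odd. Since $M$ is simply connected and not spin, $\dim M\geq4$ and $Y$ is simply connected. The map $(q,p)\mapsto(q,-p)$ restricts to a free reversor.

It remains to see that $\SH^*(W;\Z[\frac12])=0$. This is known, compare \cite{AFO}, and we recall the reason. By Viterbo's theorem, in the form due to Kragh \cite{Kr} and Abouzaid \cite{Ab}, $\SH^*(T^*M)$ is the homology of the free loop space of $M$ with coefficients twisted by the transgression $\sigma$ of $w_2(M)$. By the Hurewicz theorem $w_2(M)$ is nonzero on a sphere. This sphere is a loop in the based loop space $\Omega M$ along which $\sigma$ has holonomy $-1$. Multiplication by the points of this loop is a self-homotopy of the identity of $\Omega M$. It shows that $1=-1$ on $\Ho_*(\Omega M;\sigma)$. Thus, this group vanishes after inverting $2$. By the Serre spectral sequence the same holds for the free loop space.
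\end{proof}

\section{Brake orbits}\label{sec:brake}

\noindent In this section $Y\subset\C^n$ is star-shaped and invariant under complex conjugation. A simple brake orbit $\gamma$ of period $2a$ meets $\Lambda$ in two points, and thus consists of two Reeb chords $c,c'$ of length $a$. We denote by $c^k$ the chord of length $ka$ with the same initial point as $c$. Every Reeb chord of $\Lambda$ arises in this way.

We use the Maslov-type indices $i_{L_0}$ and $i_{L_1}$ of the linearized flow on the contact structure, normalized as in \cite[Section 2.1]{GL}. The hypersurface $Y$ is \emph{real dynamically convex} if both indices are at least one for all chords. From now on we assume the hypotheses of Theorem B.

\subsection{The degree of wrapped Floer homology}

The \emph{discrepancy} of $\gamma$ is
\[
\delta(\gamma):=\big|i_{L_0}(c^2)-i_{L_0}(c'^2)\big|.
\]
The two chords $c^k,c'^k$ have the same index for odd $k$. For even $k$ the difference of their indices does not depend on $k$, see \cite[Section 2.1]{GL}. We name the chords so that $i_{L_0}(c'^k)=i_{L_0}(c^k)+\delta(\gamma)$ for even $k$, and we set $\delta:=\sum_\gamma\delta(\gamma)$.

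\begin{Thm}[Gao-Li \cite{GL}]\label{thm:GL}$ $
\begin{enumerate}
\item For every $t>0$ which is not the length of a chord, the wrapped Floer homology of the real disk over $\F_2$ below action $t$ is one-dimensional. We denote its degree by $d(t)$. Distinct iterated brake orbits have distinct periods.
\item The values $d^\mp$ of $d$ just before and after $t=ka$ are $d^-=i_{L_0}(c'^k)-1$ and $d^+=i_{L_0}(c^k)$.
\item $\#\mathcal{B}(Y)=n+\delta$.
\item $\delta(\gamma)$ is at most the number of Floquet multipliers of $\gamma$ in $(-\infty,-1)$, counted with multiplicity.
\end{enumerate}
\end{Thm}

Here (1) is \cite[Proposition 2.4]{GL}, (3) is \cite[Theorem B]{GL}, and (4) follows from the signature formula in \cite[Appendix B]{GL}. In (2) the numbers $d^-+1$ and $d^+$ are the indices of the two chords by \cite[(2.10)]{GL}. That $d^+$ is the smaller index follows from \cite[Lemma 2.8]{GL} for the odd part of $k$, and then from \cite[Proposition 3.1]{GL} applied to $c$ at each doubling, as in \cite[Corollary 3.7]{GL}.

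We call $w=1/a$ the \emph{frequency} of $\gamma$, denote the set of frequencies by $\Fr$, and write $\delta(w)=\delta(\gamma)$. By (1) the ratio of two frequencies is irrational. By (2) the function $d$ jumps by $1$ at odd multiples of $a$ and by $1-\delta(w)$ at even multiples. Hence,
\begin{equation}\label{eqn:degree}
d(t)=\mathrm{const}+\sum_{w\in\Fr}\Big(\lfloor tw\rfloor-\delta(w)\lfloor tw/2\rfloor\Big).
\end{equation}

\subsection{Index considerations}

For functions $f,g:\N\to\R$ we write $f\sim g$ if $f-g$ is the sum of a linear and a 2-periodic function. We note that $-\lfloor k\theta\rfloor\sim\lfloor-k\theta\rfloor$ for irrational $\theta$.

\begin{Lemma}\label{lemma:bott}
For each $\gamma$ there are irrational numbers $\theta_1,\ldots,\theta_e$ with $e\leq n-1-\delta(\gamma)$ such that
\[
i_{L_0}(c^k)\sim\sum_{l=1}^e\lfloor k\theta_l\rfloor.
\]
\end{Lemma}

\begin{proof}
Let $I(\theta)$ be the $\omega$-index of $\gamma$ at $\omega=e^{2\pi i\theta}$, see \cite{Lo}. The Bott-type formulas of Liu-Zhang \cite{LZ} state that
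\[
i_{L_0}(c^k)=b(k)+\sum_{0<m<k/2}I(m/k),
\]
where $b(k)$ only depends on the parity of $k$. The same formula holds for the nullities. Since all chords are nondegenerate, no multiplier $e^{2\pi i\theta}$ with $0<\theta<\frac12$ has rational $\theta$.

On $(0,\frac12)$ the function $I$ is locally constant away from the multipliers. At a multiplier it jumps by at most the multiplicity, see \cite[Chapter 9]{Lo}. A jump by $\pm1$ at $\theta$ contributes $\mp\lfloor k\theta\rfloor$ to the sum, and a constant contributes a function $\sim0$. This gives the formula, with $e$ at most the number of multipliers on the open upper half circle. There are $2(n-1)$ multipliers, and they come in pairs $\lambda,1/\lambda$. The bound on $e$ now follows from Theorem \ref{thm:GL} (4).
\end{proof}

\begin{Def}
For $w\in\Fr$ we denote by $\Li_w$ the following list of real numbers. For each $w'\in\Fr\setminus\{w\}$ it contains $w'$ once and $-w'/2$ exactly $\delta(w')$ times. Two entries of $\Li_w$ form a \emph{resonant pair} if their sum lies in $w\Z$.
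\end{Def}

\begin{Prop}\label{prop:pairs}
For every $w\in\Fr$ the list $\Li_w$ contains $\delta$ disjoint resonant pairs.
\end{Prop}

\begin{proof}
We evaluate \eqref{eqn:degree} just after $t=k/w$. The term of $w$ itself is $\sim0$. By Theorem \ref{thm:GL} (2) and Lemma \ref{lemma:bott} we obtain
\[
\sum_{x\in\Li_w}\lfloor kx/w\rfloor+\sum_{l=1}^e\lfloor-k\theta_l\rfloor\sim0.
\]
All numbers $x/w$ and $-\theta_l$ are irrational. By Lemma \ref{lemma:floors} they can be divided into pairs with integer sums. At most $e$ entries of $\Li_w$ are paired with some $-\theta_l$. By Theorem \ref{thm:GL} (3) the list has $n-1+2\delta-\delta(w)$ entries. Since $e\leq n-1-\delta(w)$, at least $2\delta$ entries are paired among themselves.
\end{proof}

\begin{Cor}\label{cor:bound}
Let $w_{\max}$ be the largest frequency. Then there are $\delta$ disjoint pairs of frequencies with sum $w_{\max}$. In particular, $\delta\leq n-1$ and $\#\mathcal{B}(Y)\leq2n-1$.
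\end{Cor}

\begin{proof}
The entries of $\Li_{w_{\max}}$ lie in $(-w_{\max}/2,w_{\max})$. Thus, a resonant pair has sum $0$ or $w_{\max}$. The sum $0$ is impossible since ratios of distinct frequencies are irrational. If the sum is $w_{\max}$, both entries are positive. We conclude $2\delta\leq\#\Fr-1=n+\delta-1$.
\end{proof}

\subsection{Three degrees of freedom}

Let $U$ be the $\Q$-vector space spanned by $\Fr$. The frequencies are positive and pairwise non-proportional over $\Q$. Therefore, they generate a pointed cone in $U\otimes\R$, and each of its extreme rays contains exactly one frequency. We call these frequencies \emph{extreme}. There are at least two of them. For extreme $w$ there is a $\Q$-linear function $\ell:U\to\Q$ which vanishes on $w$ and is positive on all other frequencies.

\begin{Lemma}\label{lemma:extreme}
If $w$ is extreme then $\delta(w)=0$, and the $\delta$ negative entries of $\Li_w$ form resonant pairs with $\delta$ distinct frequencies.
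\end{Lemma}

\begin{proof}
The values of $\ell$ on a resonant pair are opposite, so the pair consists of a positive and a negative entry. There are $\delta-\delta(w)$ negative entries. Now the claim follows from Proposition \ref{prop:pairs}.
\end{proof}

\begin{Prop}\label{prop:three}
If $n=3$ then $\delta=0$, and thus $\#\mathcal{B}(Y)=3$.
\end{Prop}

\begin{proof}
By Corollary \ref{cor:bound} we have to exclude $\delta=2$ and $\delta=1$.\\[1ex]
\underline{Case $\delta=2$}:\quad By Corollary \ref{cor:bound} we have $\Fr=\{z,x,x',y,y'\}$ with
\[
z=x+x'=y+y'.
\]
The frequency $z$ is not extreme. We may assume that $x$ is, and we normalize its function $\ell$ by $\ell(z)=1$. Then $\ell(x')=1$ and $\ell(y)+\ell(y')=1$. On the two negative entries of $\Li_x$ we have $\ell\geq-\frac12$, so their partners are $y$ and $y'$. This forces $\ell(y)=\ell(y')=\frac12$, and the discrepancy vanishes outside $\{x',z\}$. Moreover, $y$ is congruent to $x'/2$ or $z/2$ modulo $x\Z$. Hence $x,x'$ is a basis of $U$.

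Suppose that $x'$ is extreme too. By symmetry its normalized function also takes the value $\frac12$ on $y$. Then $y=z/2$, which is impossible. Thus, we may assume that the second extreme frequency is $y$. By the same argument the discrepancy vanishes outside $\{y',z\}$, so that $\delta(z)=2$. Lemma \ref{lemma:extreme} for $x$ and for $y$ gives $y-z/2\in x\Z$ and $x-z/2\in y\Z$. Since $x,y$ are linearly independent, $z/2=x+y$. We obtain
\[
z=2x+2y,\qquad x'=x+2y,\qquad y'=2x+y.
\]
The linear function with $x\mapsto1$ and $y\mapsto-2$ vanishes on $y'$. On the list $\Li_{y'}=(x,y,x',z,-z/2,-z/2)$ it takes the values $1,-2,-3,-2,1,1$. No two of them are opposite. This contradicts Proposition \ref{prop:pairs}.\\[1ex]
\underline{Case $\delta=1$}:\quad There is one frequency $z=2v$ with $\delta(z)=1$, and there are three others. By Proposition \ref{prop:pairs} two of the others, say $w_1,w_2$, have their sum in $z\Z$.

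We claim that $\dim U=2$. Otherwise the remaining frequency $w_3$ is not in the span of $w_1,w_2$, and is therefore extreme. The partner of $-v$ in $\Li_{w_3}$ is a frequency $w$ in this span with $w-v\in w_3\Z$. This forces $w=v$, which is impossible.

Thus, there are exactly two extreme frequencies $x,y$. They differ from $z$, and we denote the fourth frequency by $m$. We use coordinates with respect to the basis $x,y$. Then $v$ and $m$ have positive coordinates. The partner of $-v$ in $\Li_x$ is $y$ or $m$, and in $\Li_y$ it is $x$ or $m$. It cannot be $m$ both times, since then $m=v$. By symmetry we may assume that it is $y$ in $\Li_x$. This means $v=(s,1)$ with $s\in\N$. The list $\Li_y$ now shows that $s=1$, or that $m$ has first coordinate $s$.

Next we consider $\Li_z=(x,y,m)$. The sum $x+y$ is not an integer multiple of $z=(2s,2)$. Hence $m+x$ or $m+y$ equals $(2qs,2q)$ for some $q\in\N$. If $m$ has first coordinate $s$, this implies $s=1$ as well. So in any case $v=(1,1)$. After possibly exchanging $x$ and $y$ we have $m=(2q-1,2q)$. The sums of two entries of $\Li_m=(x,y,2v,-v)$ are
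\[
(1,1),\quad(3,2),\quad(2,3),\quad(0,-1),\quad(-1,0),\quad(1,1).
\]
None of them is an integer multiple of $(2q-1,2q)$. This contradicts Proposition \ref{prop:pairs}.
\end{proof}

\section{A numerical example}\label{sec:example}

\noindent Proposition \ref{prop:pairs} does not force $\delta=0$ for $n=4$. The corresponding phenomenon for closed orbits was found in \cite{CGG2}. Let $x,y>0$ have irrational ratio. We take
\[
\Fr=\{x,\;y,\;x+2y,\;2x+3y,\;z\},\qquad z=2x+2y,
\]
with $\delta(z)=1$ and all other discrepancies zero. Then $\#\Fr=4+\delta$, and each list contains a resonant pair:
\begin{gather*}
y-\tfrac z2=-x,\qquad x-\tfrac z2=-y,\qquad(2x+3y)-\tfrac z2=x+2y,\\
y+z=2x+3y,\qquad x+(x+2y)=z.
\end{gather*}
We do not know whether these numbers come from a hypersurface in $\C^4$.

\appendix
\section{Sums of integer parts}\label{app}

\noindent The following lemma is a variant of the frequency matching for generalized Beatty sequences in \cite{CGG2}.

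\begin{Lemma}\label{lemma:floors}
Let $\varphi_1,\ldots,\varphi_m$ be irrational numbers with $\sum_i\lfloor k\varphi_i\rfloor\sim0$. Then they can be divided into pairs with integer sums.
\end{Lemma}

\begin{proof}
We set $g(x):=x-\lfloor x\rfloor-\frac12$. The function $f(k):=\sum_ig(k\varphi_i)$ is bounded and $f\sim0$. Hence $f$ is 2-periodic. For irrational $\psi$ it follows that the mean value of $f(k)e^{-2\pi\sqrt{-1}\,k\psi}$ over $k\in\N$ vanishes.

Let $\varphi$ be irrational. We approximate $g$ in $L^1$ by its Fej\'er sums and use that the sequence $k\varphi$ is equidistributed modulo $\Z$. This shows that the mean value of $g(k\varphi)e^{-2\pi\sqrt{-1}\,k\psi}$ equals the Fourier coefficient $\sqrt{-1}/(2\pi l)$ if $\psi\equiv l\varphi\bmod\Z$ for an integer $l$. Such an $l$ is unique and nonzero. If there is no such $l$, the mean value is zero.

We consider those $\varphi_i$ which lie on the line through $\varphi_1$ in the $\Q$-vector space $\R/\Q$. Among them we choose $\psi$ with coordinate of least absolute value. Then $\psi\equiv l\varphi_i$ is only possible for $l=\pm1$. Thus, the vanishing of the mean value says that as many $\varphi_i$ are congruent to $-\psi$ as to $\psi$. In particular, $\psi+\varphi_i\in\Z$ for some $i$. Since $\lfloor k\psi\rfloor+\lfloor k\varphi_i\rfloor\sim0$, we can remove this pair and conclude by induction.
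\end{proof}

\end{document}
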